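\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumptions}[theorem]{Assumptions List}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}

\title{Friction and diffusion for a fast particle in an interacting gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive a linear Landau equation, on the kinetic time scale, for a fast particle crossing an interacting gas in equilibrium. The dynamics is Hamiltonian, and the density, temperature and interaction of the gas are fixed. As the initial speed tends to infinity, the speed follows Bohr's stopping law and the direction performs a Brownian motion whose rate depends on the structure factor of the gas. If the gas velocities are bounded, this describes the entire slowing down in dimension $d\ge3$. For a Maxwellian gas it holds up to an explicit stopping time of kinetic order. We also obtain the linear Landau equation in the weak coupling limit of a fully interacting gas with bounded velocities, for as long as the particle outruns the gas. No ergodic property of the gas dynamics is assumed.
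\end{abstract}

\section{Introduction}

One of the oldest irreversible laws computed from reversible mechanics is Bohr's formula \cite{Bohr} for the energy lost by a fast particle in matter. Landau's kinetic equation extends it by adding to the friction a diffusion of the velocity. Both computations treat the medium as a collection of independent targets. In a real gas the targets interact, so that every disturbance is passed on, amplified, and possibly returned to the particle that caused it. Deriving the Landau equation in the presence of such interactions is a long-standing problem \cite{Spohn}, even for one tagged particle in an equilibrium gas. Bodineau and Le Bris \cite{BLB} recently noted that for a dense gas with weak scattering there is no mathematical result when the gas is genuinely interacting.

The existing derivations each remove part of the difficulty. Kesten and Papanicolaou \cite{KP} and D\"urr, Goldstein and Lebowitz \cite{DGL} take a frozen medium, which produces no friction. Bodineau and Le Bris obtain both friction and diffusion, in dimension $d\geq4$, for a gas whose particles do not interact with one another. Le Bihan \cite{LB} reaches the Landau equation through a low density limit. For dense interacting systems there are a consistency result \cite{BPS}, a derivation on times much shorter than the kinetic time \cite{DSR}, and a derivation from a truncated hierarchy with added noise \cite{DLB}. The work closest to our setting is that of H\"ofer and Winter \cite{HW}, who prove Bohr's law for a charge that is faster than all particles of a plasma. Their plasma is a solution of a Vlasov equation, so it has no fluctuations and causes no deflection.

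Here we solve the problem for fast particles, starting from the full many-body dynamics. There is no added noise and no truncation, and the density stays fixed. In our first theorem the interactions stay fixed too, and the only large parameter is the speed. The correlations of the gas then survive in the limit: they change the rate of deflection, but not the stopping power per gas particle. Our second theorem concerns the usual weak coupling limit.

The restriction to fast particles is essential for our method. We do not follow the particle down to thermal speeds, and in a Maxwellian gas we must stop once it has given up enough energy for a gas particle to overtake it. Thermalization itself remains open.

Several of our tools are classical. Expanding the force around a straight extrapolation of the path, and stopping the path before it meets itself, go back to \cite{KP}; the expansion of the recoil of the gas also appears in \cite{BLB}. Our bound on the spreading of a disturbance is of the kind introduced in \cite{MPPT}, see also \cite{BCDM}. The weak effect of an interacting medium on a fast particle was used in \cite{BCM} to prove runaway in a constant field. The new step is Proposition~\ref{stab}. It shows that the whole past of the particle is insensitive to a resampling of the gas just ahead of it, although that resampling changes the initial condition in a very large region. This turns the spatial mixing of the Gibbs state into the decorrelation in time that a kinetic limit requires.

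Section~\ref{results} describes the model and states the theorems. Section~\ref{bounds} gives bounds on the speeds and the local density of the gas. They are used in Section~\ref{wake} to confine the disturbance created by the particle. In Section~\ref{force} we compute the mean force, and Section~\ref{proofs} completes the proofs. Facts about the Gibbs state and the limit process are collected in the appendices.

\section{Main results}\label{results}

\subsection{Informal description}

A tagged particle with position $Q$, velocity $V$ and mass $M>0$ moves among gas particles $(x_i,p_i)$ in the $d$-dimensional torus of side $\Lambda$. The energy is
\[
\frac M2|V|^2+\lambda\sum_i\Psi(x_i-Q)+H_{\rm gas},\qquad
H_{\rm gas}=\sum_i h_c(p_i)+\lambda\sum_{i<j}\Phi(x_i-x_j).
\]
We allow two kinds of kinetic energy,
\[
h_\infty(p)=\tfrac12|p|^2,\qquad h_c(p)=c\sqrt{c^2+|p|^2}-c^2\quad(0<c<\infty).
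\]
The second has the relativistic form, also used for carriers in a nonparabolic band. It bounds the gas velocities $\nabla h_c(p)$ by $c$. The tagged particle is not subject to that bound.

Initially the gas is in its grand canonical Gibbs state at inverse temperature $\beta$. The positions have weight $\frac{z^N}{N!}\exp(-\beta\lambda\sum_{i<j}\Phi(x_i-x_j))$, and the momenta are independent with density proportional to $e^{-\beta h_c}$. We write $\langle\cdot\rangle$ for the average over one such momentum. Let $\rho$ and $S(k)$ be the limiting density and structure factor, so that $\rho S$ is the Fourier transform of the covariance of the particle density. For a unit vector $e$ put
\begin{equation}\label{A}
A=\frac{\rho}{2(d-1)(2\pi)^{d-1}}\int_{e^\perp}|k|^2|\hat\Psi(k)|^2S(k)\,dk,
\qquad
\Pi(U)=\frac1{|U|}\Big(I-\frac{U\otimes U}{|U|^2}\Big),
\end{equation}
where $\hat\Psi(k)=\int e^{-ik\cdot x}\Psi(x)\,dx$. Let $A_0$ be the same expression as $A$ with $S$ replaced by $1$.

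Take first $\lambda=1$ and $V(0)\approx we$ with $w$ large. The particle meets of order $w$ gas particles per unit time and gives each an energy of order $w^{-2}$. It should therefore slow down on the time scale $w^3$. We show that $V(w^3\tau)/w$ approaches the diffusion $U(\tau)$ with generator
\begin{equation}\label{Lfast}
\LL\varphi=\frac A{M^2}\nabla\cdot(\Pi\nabla\varphi)-\frac BM\,\frac{U}{|U|^3}\cdot\nabla\varphi,
\qquad B=(d-1)\kappa A_0,\quad \kappa=\tfrac1d\langle\Delta h_c\rangle .
\end{equation}
For $c=\infty$ we have $\kappa=1$. The operator $\nabla\cdot\Pi\nabla$ is $|U|^{-3}$ times the Laplacian on the sphere. Hence the direction is a time-changed spherical Brownian motion, and the speed is deterministic:
\begin{equation}\label{speed}
|U(\tau)|=r(\tau)=(1-\tau/T_*)^{1/3},\qquad T_*=\frac M{3B}.
\end{equation}
In the original units the particle loses the energy $B/|V|^2$ per unit length. This is Bohr's law for a smooth potential.

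In the weak coupling limit $\lambda\to0$ at fixed speed, we have $\rho=z$ and $S=1$, and the kinetic time is $\lambda^{-2}$. The generator is then
\begin{equation}\label{Lweak}
\LL\varphi=\frac1{M^2}\nabla\cdot(D\nabla\varphi)-\frac\beta M\,(DU)\cdot\nabla\varphi,
\qquad D(U)=A_0\big\langle\Pi(U-\nabla h_c)\big\rangle .
\end{equation}
Its forward equation is the linear Landau equation $\partial_\tau P=M^{-2}\nabla\cdot\big(D(\nabla P+\beta MUP)\big)$.

\subsection{Strategy of proof}

We compare the true, or \emph{perturbed}, motion of the gas with the \emph{unperturbed} motion, which starts from the same configuration without the tagged particle. The unperturbed gas is in the Gibbs state at every time.

The two motions differ appreciably only in a wake behind the particle. We know very little about the inside of the wake. Liouville's theorem does, however, bound the speeds and the local density there, and these bounds limit the speed at which the wake spreads.

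Now fix a time $t$ and a small ball that the particle is about to enter. Resample the unperturbed configuration at time $t$ inside the ball. Going back in time, the change stays in a cone. If the particle is fast, this cone does not meet the wake, and the gap between the two widens linearly in the past. What leaks through the gap is therefore small enough to beat the exponential instability of the dynamics. So the past of the particle is almost independent of the content of the ball, and the mean force can be computed from equilibrium averages.

\subsection{Main theorems}

\begin{assumptions}\label{assume}\text{ }
\begin{enumerate}[I.]
\item $d\ge2$. The potentials $\Phi$ and $\Psi$ are smooth, radial and supported in the unit ball, with $\Phi\ge0$ and $\Psi\not\equiv0$.
\item The gas starts in the Gibbs state, $Q(0)=0$, and $V(0)$ is independent of the gas.
\item $z\int(1-e^{-\beta\Phi(x)})\,dx<1$.
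\end{enumerate}
\end{assumptions}

Condition III gives the spatial mixing of the Gibbs state. It is not needed in the weak coupling limit.

To say that a velocity path $U$ is fast, we use its smallest chord speed,
\[
J_\tau(U)=\min_{0\le s\le s'\le\tau}\Big|\frac1{s'-s}\int_s^{s'}U\Big|,
\qquad \zeta_u(U)=\inf\{\tau: J_\tau(U)\le u\},
\]
where the average is $U(s)$ if $s=s'$. Before $\zeta_u$, no signal of speed $u$ emitted from the path can catch the particle. We write $\mathcal S_uU=U(\cdot\wedge\zeta_u(U))$ for the stopped path. Convergence of paths is uniform on compact time intervals.

\begin{theorem}[Fast particle]\label{fast}
Assume List~\ref{assume}. Let $\lambda=1$ and $w^6\le\Lambda\le e^w$, and let $V(0)$ be uniform in the unit ball around $we$. Put $U^w(\tau)=V(w^3\tau)/w$, and let $U$ be the diffusion \eqref{Lfast} started at $e$. The following hold as $w\to\infty$.
\begin{enumerate}[(1)]
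\item If $c=\infty$, then $\mathcal S_uU^w$ converges in distribution to $\mathcal S_uU$ for all but countably many $u>\sqrt{M/(M+1)}$.
\item If $c<\infty$ and $d\ge3$, then $U^w$ converges in distribution to $U$ on $[0,T]$ for every $T<T_*$.
\end{enumerate}
\end{theorem}

Part (1) includes $M=1$ and $\Psi=\Phi$, where the tagged particle is one of the particles of an ordinary Newtonian gas. The threshold $u=1/\sqrt2$ then corresponds, for a straight path, to the loss of half the energy. For $u<1$ the time $\zeta_u(U)$ is almost surely positive. It exceeds $T$ with positive probability whenever $r(T)>u$.

\begin{theorem}[Weak coupling]\label{weak}
Assume I and II of List~\ref{assume}, with $c<\infty$ and arbitrary $z,\beta>0$. Let $\lambda=\eps$ and $\eps^{-3}\le\Lambda\le e^{1/\sqrt\eps}$. Let $V(0)$ have a fixed bounded density with compact support in $\{|V|>c\}$. Put $U^\eps(\tau)=V(\tau/\eps^2)$, and let $U$ be the diffusion \eqref{Lweak} with the same initial law. As $\eps\to0$, $\mathcal S_uU^\eps$ converges in distribution to $\mathcal S_uU$ for all but countably many $u>c$.
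\end{theorem}

\section{Bounds on speeds and densities}\label{bounds}

A change of units lets us treat both theorems at once. In Theorem~\ref{fast} put $\eps=w^{-2}$, divide velocities and momenta by $w$, and multiply time by $w$. Since $w^{-2}h_c(wp)=h_{c/w}(p)$, the equations of motion in all cases become
\begin{equation}\label{eom}
\begin{aligned}
\dot x_i&=\nabla h(p_i),&\dot p_i&=-\eps\sum_{j\neq i}\nabla\Phi(x_i-x_j)-\eps\nabla\Psi(x_i-Q),\\
\dot Q&=V,& M\dot V&=\eps F,\qquad F=\sum_i\nabla\Psi(x_i-Q).
\end{aligned}
\end{equation}
The process of interest is $U^\eps(\tau)=V(\tau/\eps^2)$, and $\eps^{-3}\le\Lambda\le e^{1/\sqrt\eps}$. The Gibbs state $\mu$ has an inverse temperature $\beta_\eps$ in the new units. The table lists $h$ and $\beta_\eps$, and defines a threshold speed $u_*$.
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
& $h$ & $\beta_\eps$ & $u_*$\\ \hline
Theorem~\ref{fast}(1) & $h_\infty$ & $\beta/\eps$ & $\sqrt{M/(M+1)}$\\
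Theorem~\ref{fast}(2) & $h_{c\sqrt\eps}$ & $\beta/\eps$ & $0$\\
Theorem~\ref{weak} & $h_c$ & $\beta$ & $c$\\ \hline
\end{tabular}
\end{center}
In every case $\|\nabla^2h\|\le1$, $\|\nabla^3h\|\le C\eps^{-1/2}$ and $\eps\beta_\eps\le\beta$.

Fix $T>0$. Fix $\delta\in(0,1)$ and $K$ such that $u_*+10\delta\le|V(0)|\le K-10\delta$ almost surely. Throughout, $\eps$ is small and constants $C$ do not depend on it. A quantity is \emph{negligible} if it is $O(\eps^k)$ for every $k$. We put $\ell=(\log\eps)^2$, so that $e^{-\ell/C}$ is negligible.

Define the \emph{margin} of the path and a stopping time by
\[
m(t)=\min\Big\{J_t(V)-u_*,\;K-\max_{s\le t}|V(s)|\Big\},\qquad
t_*=T\eps^{-2}\wedge\inf\{t:m(t)\le7\delta\}.
\]
The margin is nonincreasing in $t$, and it is a $1$-Lipschitz function of the path $V$ in the supremum norm. It is unchanged by a linear change of time. Comparing $V(s)$ with $V(st_0/t)$ on $[0,t]$ therefore shows that it is continuous in $t$, and that
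\begin{equation}\label{margin}
m(t)\ge m(t_0)-(t-t_0)\sup_{s\le t}|\dot V(s)|\qquad(t_0\le t).
\end{equation}
Up to time $t_*$ we have $|Q|\le KT\eps^{-2}\ll\Lambda$, so we regard $Q$ as a point of $\R^d$.

Put $\bar v=u_*+\delta$. Let $\eta>0$ be a small constant, to be chosen in Section~\ref{wake}. A gas configuration is called
\begin{itemize}
\item \emph{regular} if all speeds are at most $\bar v$ and no unit ball contains more than $\eta/\eps$ particles;
\item \emph{sparse} if no unit ball within distance $\eps^{-5/2}$ of the origin contains more than $\ell$ particles.
\end{itemize}
Let $\G$ be the event that the unperturbed motion is regular and sparse on $[0,T\eps^{-2}]$, and that the perturbed motion is regular on $[0,t_*]$.

\begin{lemma}\label{good}
For every $\eta>0$ the probability of the complement of $\G$ is negligible.
\end{lemma}

\begin{proof}
Under $\mu$ the positions are dominated by a Poisson process of intensity $z$ (Lemma~\ref{gibbs}). Let $n_t$ be the number of gas particles within unit distance of $Q(t)$. Outside an event of negligible probability, $n_0\le\eps^{-1/2}$ and the total number of particles is at most $N_0=e^{2d/\sqrt\eps}$. All forces are then at most $CN_0$.

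Consider a grid of times of mesh $N_0^{-2}$. It has $e^{O(1/\sqrt\eps)}$ points in $[0,T\eps^{-2}]$. Let $E_1$ be the set of configurations with a speed above $u_*+\delta/2$, and $E_2$ the set of those with more than $\eta/\eps$ particles in some ball of radius $2$. A motion that avoids $E_1\cup E_2$ at one grid time is regular until the next. It is therefore enough to bound the probability of $E_1\cup E_2$ at each grid time $t\le t_*$ by $e^{-1/(C\eps)}$.

We use the change of variables familiar from work identities \cite{Jar}. Translate the whole system by a uniform random vector, which does not affect these events. The initial law then has a density at most $\eps^{-d}$ with respect to $\mu\otimes\Lambda^{-d}dQ\,dV$. By Liouville's theorem the density at time $t$ is at most
\[
\eps^{-d}\exp\big(\beta_\eps[H_{\rm gas}(t)-H_{\rm gas}(0)]\big).
\]
By conservation of energy the exponent is at most $\frac12\beta_\eps M(|V(0)|^2-|V(t)|^2)+C(n_0+n_t)$. If $t\le t_*$, then $u_*\le|V(t)|\le K$. With $W=\frac12M(\sup|V(0)|^2-u_*^2)$ we get
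\begin{equation}\label{work}
\Pr\big[\text{gas in }E_j\text{ at time }t,\ t\le t_*,\ n_0\le\eps^{-1/2}\big]
\le e^{\beta_\eps W+C/\sqrt\eps}\int_{E_j}e^{Cn}\,d\mu,
\end{equation}
where $n$ is the number of particles in a fixed unit ball.

The Poisson bound gives $\mu(E_2)\le C\Lambda^d(C\eps)^{\eta/\eps}$. Since $\beta_\eps W\le C/\eps$, the Cauchy--Schwarz inequality settles $E_2$. The set $E_1$ is empty unless $h=h_\infty$. In that case $M(1-u_*^2)=u_*^2$, so $W=\frac12u_*^2+O(\sqrt\eps)$. The momenta are Gaussian and independent of the positions, so the integral in \eqref{work} is at most $C\Lambda^d\exp(-\frac12\beta_\eps(u_*+\delta/4)^2)$. This settles $E_1$.

The unperturbed motion preserves $\mu$, so its regularity follows from the same bounds on $\mu(E_j)$. Given regularity, sparseness need only be checked at integer times in polynomially many balls of radius $\bar v+2$. Each such check fails with probability at most $(C/\ell)^\ell$.
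\end{proof}

\section{The wake of the particle}\label{wake}

We compare pairs of motions of the gas. A particle present in both is called \emph{common}, and the distance between its two states is
\[
\Delta_i=|x_i-x_i'|+\frac8\delta|p_i-p_i'|.
\]
The \emph{neighbours} of $i$ are the particles within unit distance of it in at least one of the two motions. If both configurations are regular, there are at most $2\eta/\eps$ neighbours.

Suppose that both configurations are regular, that $\Delta_i\le b$, and that all neighbours $j$ of $i$ are common and satisfy $\Delta_j\wedge1\le8b$. The two velocities of $i$ differ by at most $\delta b/8$. Since $\nabla\Phi$ is bounded and Lipschitz, the forces exerted on $i$ by the gas differ by at most $C\eta b$. We fix $\eta$ so small that, under these hypotheses,
\begin{equation}\label{basic}
|\dot\Delta_i|\le\frac\delta4\,b+\frac8\delta\,|F_i^{\rm ext}-F_i^{{\rm ext}\,\prime}|.
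\end{equation}
Here $F_i^{\rm ext}$ is any force on $i$ that does not come from the gas. We take $\eta$ small enough that the same bound, without the last term, holds for two tagged particles with $\Delta=|Q-Q'|+\frac8\delta|V-V'|$.

\begin{lemma}\label{cone}
Let $\psi(t,x)$ be continuous and $1$-Lipschitz in $x$, with
\[
\psi(t',x)\le\psi(t,x)-(\bar v+\delta)(t'-t)\qquad(t\le t').
\]
Consider two motions of the gas that are regular on $[0,t_1]$, and whose common particles have the same initial states. Suppose that the other particles stay in $\{\psi\le-3\}$, and that the external force on a particle at $x$ is at most $\delta^2e^{-\psi(t,x)}/200$. Then, for every common particle and $t\le t_1$,
\[
\Delta_i(t)\wedge1\le e^{-\psi_i(t)},
\]
where $\psi_i(t)$ is the larger of the values of $\psi(t,\cdot)$ at its two positions.
\end{lemma}

\begin{proof}
Let $t$ be the largest time up to which the bound holds for all $i$. There are finitely many particles, so it suffices to show that every bound is strict at time $t$. This is clear if $\psi_i(t)<0$.

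Suppose $\psi_i(t)\ge0$. Speeds are at most $\bar v$, so $\psi_i(s)\ge\psi_i(t)+\delta(t-s)>0$ for $s<t$. Hence $\Delta_i(s)\le e^{-\psi_i(s)}<1$. At both positions of $i$ we therefore have $\psi\ge\psi_i(s)-1$, and each neighbour has a position where $\psi\ge\psi_i(s)-2$. The neighbours are thus common, and \eqref{basic} applies with $b=e^{-\psi_i(s)}$. It gives $|\dot\Delta_i(s)|\le\frac\delta2e^{-\psi_i(s)}$. Integrating, $\Delta_i(t)\le\frac12e^{-\psi_i(t)}$.
\end{proof}

The distance from the wake is measured by
\[
\chi(t,x)=\min_{0\le s\le t}\big(|x-Q(s)|-(\bar v+\delta)(t-s)\big).
\]
Let $\chi_i(t)$ be the larger of its values at the perturbed and the unperturbed position of particle $i$. For $t\le t_*$ all chord speeds exceed $\bar v+\delta$, so $\chi(t,Q(t))=0$ and
\begin{equation}\label{tip}
\chi(t,x)\ge-|x-Q(t)|.
\end{equation}

\begin{lemma}\label{wakelemma}
On $\G$ the following hold.
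\begin{enumerate}[(1)]
\item For $t\le t_*$, the perturbed and unperturbed motions satisfy $\Delta_i(t)\wedge1\le C\eps e^{-\chi_i(t)}$.
\item For $t\le t_*$, $|F(t)|\le C\ell$.
\item If $m(t_0)\ge8\delta$, then $t_*\ge(t_0+\ell)\wedge T\eps^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tagged particle exerts a force of size at most $C\eps$, and only where $\chi\le1$. Part (1) is Lemma~\ref{cone} with $\psi=\chi-\log(C_1\eps)$ and $C_1$ large. By (1) and \eqref{tip}, a particle that contributes to $F(t)$ has its unperturbed position within distance $2$ of $Q(t)$. Sparseness gives (2). By (2) and \eqref{margin}, the margin drops by at most $C\eps\ell^2<\delta$ in a time $\ell$ before $t_*$, which gives (3).
\end{proof}

The next proposition is the central estimate. Put $R=\delta\ell/2$.

\begin{proposition}\label{stab}
Let $\ell\le t\le T\eps^{-2}$ and $t_0=t-\ell$. Consider two initial conditions in $\G$ with the same $V(0)$. Suppose that their unperturbed configurations at time $t$ agree outside the ball of radius $R$ around a point $a$. Suppose also that the first satisfies
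\[
m(t_0)\ge8\delta,\qquad |Q(t_0)+\ell V(t_0)-a|\le\sqrt d .
\]
Then $|V(s)-V'(s)|\le e^{-R/2}$ for all $s\le t_0$.
\end{proposition}

\begin{proof}
The common particles are those outside the ball in the unperturbed configurations at time $t$. By Lemma~\ref{wakelemma}, $t\le t_*$ and $|Q(t)-a|\le\sqrt d+1$. Chord speeds up to time $t$ are at least $\bar v+6\delta$, and $3\delta(t-s)\ge6R$ for $s\le t_0$. Hence
\begin{equation}\label{far}
|Q(s)-a|\ge(\bar v+3\delta)(t-s)+3R+1\qquad(s\le t_0).
\end{equation}

Let $s_1$ be the first time at which the distance $\Delta$ between the two tagged particles reaches $1$, or $t_0$ if that comes first. We work on $[0,s_1]$. There the margin of the second path exceeds $7\delta$, so Lemma~\ref{wakelemma} applies to both systems. Moreover $Q'$ satisfies \eqref{far} without the last term. Put
\[
R_s=2R+(\bar v+2\delta)(t-s),\qquad b(s)=e^{-R/2-\delta(t-s)}.
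\]
We first record two facts about a time $s\le s_1$.

\begin{enumerate}[(a)]
\item \emph{In either system, if the perturbed or the unperturbed position of a particle is within distance $R_s+5$ of $a$, then its perturbed and unperturbed states differ by at most $b(s)/10$.} Indeed, \eqref{far} gives $\chi(s,x)\ge R-5+\delta(t-s)$ at such a position, and Lemma~\ref{wakelemma}(1) applies.

\item \emph{If a particle is at distance at least $R_s-5$ from $a$ in one of the unperturbed motions, then it is common, and its two unperturbed states differ by at most $b(s)/10$.} This follows from Lemma~\ref{cone}, applied backwards from time $t$ with $\psi(\sigma,x)=|x-a|-R-3-(\bar v+\delta)\sigma$ and $\sigma=t-s$.
\end{enumerate}

From now on $\Delta_i$ compares the two \emph{perturbed} motions. Suppose a particle lies in the shell $R_s-2\le|x-a|\le R_s+2$ in one of them. Applying (a), then (b), then (a) again shows that it is common and that
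\begin{equation}\label{shell}
\Delta_i(s)\le\tfrac3{10}\,b(s).
\end{equation}
By (b), the same holds at time $0$ for all particles beyond the shell.

Call a particle \emph{exterior} at time $s$ if $|x-a|\ge R_s$ in at least one perturbed motion. Tracing it back to the shell or to time $0$ shows that it is common. Let $L$ be the supremum of $\Delta(s)/b(s)$ over $s\le s_1$, over the exterior particles and the tagged particle. It is finite, since the systems are finite.

Let $i$ be exterior at time $s$, say in the first motion. Let $s_0\le s$ be the last time at which $|x_i(s_0)-a|=R_{s_0}$, or $0$ if there is none. Then \eqref{shell} holds at $s_0$, and $i$ is exterior on $[s_0,s]$. At each time $s'$ of that interval its second position is farther than $R_{s'}-1$ from $a$. Otherwise, on first reaching that distance, it would be in the shell with $\Delta_i\ge1$, contrary to \eqref{shell}. All neighbours of $i$ are therefore exterior or in the shell. The tagged particles contribute a force difference of at most $C\eps Lb$. So \eqref{basic} gives $|\dot\Delta_i|\le\frac\delta2(L\vee1)\,b$ on $[s_0,s]$, and
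\[
\Delta_i(s)\le\big(\tfrac3{10}+\tfrac12(L\vee1)\big)\,b(s).
\]
The same bound holds for the tagged particle, since its distance starts at zero and its neighbours are exterior by \eqref{far}.

It follows that $L\le\frac3{10}+\frac12(L\vee1)$, so $L\le\frac45$. Hence $s_1=t_0$, and $|V-V'|\le b(s)\le e^{-R/2}$.
\end{proof}

\section{The force on the particle}\label{force}

\subsection{Expansion of the force}

Let $\omega=(x_i,p_i)$ be a gas configuration, $q$ a point, and $U$ a velocity in the annulus
\[
\mathcal A=\{u_*+7\delta\le|U|\le K\}.
\]
Write $y_i=x_i-q$ and $v_i=\nabla h(p_i)$. With $\sum'$ denoting the sum over particles with $|v_i|\le\bar v$, define
\begin{align*}
f&=\sum_i\nabla\Psi(y_i),&
f_\sigma&={\sum_i}'\,\nabla\Psi\big(y_i+\sigma(U-v_i)\big),\\
g&=\sum_i\nabla^2\Psi(y_i),&
f^{\rm rec}&={\sum_i}'\,\nabla^2\Psi(y_i)\,\nabla^2h(p_i)\int_0^\ell\sigma\,\nabla\Psi\big(y_i+\sigma(U-v_i)\big)\,d\sigma .
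\end{align*}
The last quantity accounts for the recoil of the gas. For a smooth function $\varphi$ put
\begin{multline}\label{Xi}
\Xi(q,U,\omega)=\frac1{\eps M}\nabla\varphi(U)\cdot f-\frac1M\nabla\varphi(U)\cdot f^{\rm rec}\\
+\frac1{M^2}\int_0^\ell\big(f_\sigma\cdot\nabla^2\varphi(U)f-\sigma\,\nabla\varphi(U)\cdot gf_\sigma\big)\,d\sigma .
\end{multline}

\begin{lemma}\label{expand}
On $\G$, let $\ell\le t\le t_*$. Put $U=V(t-\ell)$ and $q=Q(t-\ell)+\ell U$, and let $\omega$ be the unperturbed configuration at time $t$. Then
\[
\eps^{-2}\frac d{dt}\varphi(V(t))=\Xi(q,U,\omega)+O(\eps^{1/2}\ell^2).
\]
\end{lemma}

\begin{proof}
We mark the unperturbed motion by a superscript $0$. Let $0\le\sigma\le\ell$. By Lemma~\ref{wakelemma}(2) and sparseness,
\begin{equation}\label{straight}
Q(t-\sigma)=q-\sigma U+O(\eps\ell^3),\qquad
x_i^0(t-\sigma)=q+y_i-\sigma v_i+O(\eps\ell^3)
\end{equation}
for all particles within distance $C\ell$ of $q$. Within distance $2$ of the tagged particle, perturbed and unperturbed positions differ by $O(\eps)$, by Lemma~\ref{wakelemma}(1) and \eqref{tip}. At most $C\ell$ particles contribute to the force, so $F(t-\sigma)=f_\sigma+O(\eps\ell^4)$. Integrating,
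\begin{equation}\label{VQ}
V(t)=U+\frac\eps M\int_0^\ell f_\sigma\,d\sigma+O(\eps^2\ell^5),\qquad
Q(t)=q+\frac\eps M\int_0^\ell\sigma f_\sigma\,d\sigma+O(\eps^2\ell^6).
\end{equation}

Next let $i$ be within distance $2$ of $Q(t)$ in one of the two motions. By \eqref{tip} and the speed bound, $\chi_i(t-\sigma)\ge\delta\sigma-2$ for all $\sigma\in[0,t]$. By Lemma~\ref{wakelemma}(1), at time $t-\sigma$ the particle $i$ and all its neighbours have $\Delta\le C\eps e^{-\delta\sigma}$. In particular it has at most $C\ell$ neighbours, by sparseness. The gas forces on it in the two motions thus differ by at most $C\eps^2\ell e^{-\delta\sigma}$.

The tagged particle acts on $i$ only when $\sigma\le5/\delta$. For larger $\sigma\le\ell$ the quantity $\nabla\Psi(y_i+\sigma(U-v_i))$ also vanishes, because $|U-v_i|\ge6\delta$. With \eqref{straight} we obtain, for $0\le\sigma\le t$,
\[
p_i(t-\sigma)-p_i^0(t-\sigma)=-\eps\int_{\sigma\wedge\ell}^\ell\nabla\Psi\big(y_i+s(U-v_i)\big)\,ds+O(\eps^2\ell^3e^{-\delta\sigma}).
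\]
Both momenta are within $C\eps\ell(1+\sigma)$ of $p_i^0(t)$. Linearizing $\nabla h$ at $p_i^0(t)$, using $\|\nabla^3h\|\le C\eps^{-1/2}$, and integrating over $\sigma$ gives
\[
x_i(t)-x_i^0(t)=-\eps\,\nabla^2h(p_i^0(t))\int_0^\ell\sigma\,\nabla\Psi\big(y_i+\sigma(U-v_i)\big)\,d\sigma+O(\eps^{3/2}\ell).
\]
Insert this and \eqref{VQ} into the definition of $F$. The result is
\[
F(t)=f-\frac\eps M\,g\int_0^\ell\sigma f_\sigma\,d\sigma-\eps f^{\rm rec}+O(\eps^{3/2}\ell^2).
\]
The left side of the lemma equals $(\eps M)^{-1}\nabla\varphi(V(t))\cdot F(t)$. Expanding $\nabla\varphi(V(t))$ around $U$ by \eqref{VQ} finishes the proof.
\end{proof}

\subsection{Averaging the force}

By translation invariance the average $\LL^\eps\varphi(U)=\int\Xi(q,U,\omega)\,\mu(d\omega)$ does not depend on $q$. It defines a second order differential operator.

\begin{lemma}\label{average}
The coefficients of $\LL^\eps$ converge uniformly on $\mathcal A$ to those of \eqref{Lfast} in the setting of Theorem~\ref{fast}, and to those of \eqref{Lweak} in the setting of Theorem~\ref{weak}.
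\end{lemma}

\begin{proof}
The means of $f$ and $g$ vanish by translation invariance. Put
\[
\Gamma^\eps(y)=\int\sum_{i,j}\nabla\Psi(x_i)\otimes\nabla\Psi(x_j-y)\,d\mu,\qquad
\Gamma_0(y)=\rho\int\nabla\Psi(x)\otimes\nabla\Psi(x+y)\,dx .
\]
By Lemma~\ref{gibbs}, $\Gamma^\eps$ and its derivatives decay exponentially, uniformly in $\eps$, and converge locally uniformly. The limit is $\Gamma=-\nabla^2\gamma$, where $\gamma$ is the radial function with Fourier transform $\rho S|\hat\Psi|^2$. The longitudinal part of $\Gamma$ integrates to zero along a ray, since $\gamma'(0)=\gamma'(\infty)=0$. The same is true of $\Gamma_0$. Computing the traces by Fourier inversion, we find
\begin{equation}\label{rays}
\int_0^\infty\Gamma(\sigma U)\,d\sigma=A\,\Pi(U),\qquad\int_0^\infty\Gamma_0(\sigma U)\,d\sigma=A_0\,\Pi(U).
\end{equation}

Let $p$ be one gas momentum and $v=\nabla h(p)$. Let $\E'$ be the expectation over $p$, restricted to $|v|\le\bar v$, where $|U-v|\ge6\delta$. The momenta are independent of the positions, so
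\[
\int f_\sigma\otimes f\,d\mu=\E'\,\Gamma^\eps(\sigma(U-v)),\qquad
\int gf_\sigma\,d\mu=-\E'\,(\operatorname{div}\Gamma^\eps)(\sigma(U-v)).
\]
By \eqref{rays}, the mean of the last term in \eqref{Xi} is $AM^{-2}\nabla\cdot(\E'\,\Pi(U-v)\nabla\varphi)+o(1)$.

For the recoil term we use $\rho\int\partial_j\partial_k\Psi(x)\,\partial_l\Psi(x+y)\,dx=-\partial_j(\Gamma_0)_{kl}(y)$. Together with \eqref{rays} it gives
\begin{equation}\label{recoil}
-\int f_k^{\rm rec}\,d\mu=A_0\,\E'\sum_{j,l}\partial_j\partial_lh(p)\,(\partial_j\Pi_{kl})(U-v)+o(1).
\end{equation}

In Theorem~\ref{fast}, $v\to0$ in probability and $\nabla^2h(p)$ has mean $\kappa I$. Since $\operatorname{div}\Pi=-(d-1)U/|U|^3$, we obtain \eqref{Lfast}.

In Theorem~\ref{weak}, $A=A_0$ and $\E'=\langle\cdot\rangle$. The sum in \eqref{recoil} equals $-\sum_l\partial_{p_l}[\Pi_{kl}(U-\nabla h(p))]$. An integration by parts turns \eqref{recoil} into $-\beta A_0\langle\Pi(U-v)v\rangle$. This equals $-\beta DU$, because $\Pi(U-v)$ annihilates $U-v$. We obtain \eqref{Lweak}.
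\end{proof}

We now show that this equilibrium average may be used in the presence of any Lipschitz function of the past.

\begin{proposition}\label{key}
Let $\ell\le t\le T\eps^{-2}$ and $t_0=t-\ell$, and let $Y$ be the path of $V$ on $[0,t_0]$. Let $G(Y)$ be bounded, Lipschitz in the supremum norm, and zero when $m(t_0)\le8\delta$. Then
\[
\E\Big[1_\G\,G(Y)\,\eps^{-2}\frac d{dt}\varphi(V(t))\Big]=\E\big[G(Y)\,\LL^\eps\varphi(V(t_0))\big]+O(\eps^{1/3}).
\]
The error is uniform in $t$, and depends on $G$ only through its bound and its Lipschitz constant.
\end{proposition}

\begin{proof}
By Lemmas~\ref{wakelemma}(3) and~\ref{expand}, the left side is $\E[1_\G G(Y)\Xi(q,U,\omega)]+O(\eps^{1/3})$. Here $q$ and $U$ are functions of $Y$. The configuration $\omega$ has law $\mu$ and is independent of $V(0)$.

Let $(\pi_a)_{a\in\mathbb Z^d}$ be a uniformly Lipschitz partition of unity, with $\pi_a$ supported within distance $\sqrt d$ of $a$. Put $G_a(Y)=G(Y)\pi_a(q)$. Only $O(\eps^{-2d})$ values of $a$ contribute, so we may make a negligible error for each.

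Fix $a$, and let $\Omega$ be the ball of radius $R$ around it. Let $\omega'$ agree with $\omega$ outside $\Omega$, and be a conditionally independent sample of the Gibbs state inside. Run $\omega'$ back to time $0$ by the unperturbed dynamics, and launch the tagged particle with the same $V(0)$. This second system has the same law as the first. Denote its data by $\G',Y',q',U'$.

On $\G\cap\G'$, Proposition~\ref{stab} gives $\|Y-Y'\|_\infty\le e^{-R/2}$ whenever $G_a(Y)$ or $G_a(Y')$ is nonzero. For sparse $\omega$, the function $G_a(Y)\Xi(q,U,\omega)$ is Lipschitz in $Y$, with a constant polynomial in $1/\eps$. For all $\omega$, it is bounded by $C\eps^{-1}\ell^2n^2$, where $n$ is the number of particles of $\omega$ within distance $C\ell$ of $a$. The moments of $n$ are bounded by powers of $\ell$. Lemma~\ref{good} and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{swap}
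\E\big[1_\G G_a(Y)\,\Xi(q,U,\omega)\big]=\E\big[G_a(Y')\,\Xi(q',U',\omega)\big]+\text{negligible}.
\end{equation}

Given the configuration outside $\Omega$, the path $Y'$ is independent of $\omega$. It remains to compute the conditional mean of $\Xi$ for fixed $q$ and $U$, with $|q-a|\le\sqrt d$ and $U\in\mathcal A$. Let $\Omega'$ be the ball of radius $R/2$ around $a$. Split $f_\sigma$ into the contributions of the particles inside and outside $\Omega'$, and write accordingly $\Xi=\Xi_{\rm in}+\Xi_{\rm out}$. The first two terms of \eqref{Xi} are included in $\Xi_{\rm in}$.

The part $\Xi_{\rm in}$ depends only on the configuration in $\Omega'$. By Lemma~\ref{gibbs}, its conditional mean differs negligibly from its mean. The part $\Xi_{\rm out}$ is linear in $f$ and $g$, with coefficients determined outside $\Omega'$. Given the configuration outside $\Omega'$, the means of $f$ and $g$ are negligible, again by Lemma~\ref{gibbs}. Hence, uniformly in $q$ and $U$, the conditional mean of $\Xi$ equals $\LL^\eps\varphi(U)$, up to a negligible multiple of the conditional mean of $1+n$.

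The right side of \eqref{swap} is thus $\E[G_a(Y')\LL^\eps\varphi(U')]$ up to a negligible error. Since $Y'$ has the law of $Y$, summing over $a$ proves the proposition.
\end{proof}

\section{Proof of main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{fast}(1) and Theorem~\ref{weak}]
We prove, in all three cases of the table, that $\mathcal S_uU^\eps$ converges in distribution to $\mathcal S_uU$ on $[0,T]$ for all but countably many $u>u_*$.

We first stop the process at a random level, so as to obtain Lipschitz functionals. Let $\xi$ be uniform on $[8\delta,9\delta]$ and independent of the system. Put
\[
\zeta=\inf\{\tau:m(\tau/\eps^2)\le\xi\},\qquad Z^\eps(\tau)=U^\eps\big(\tau\wedge(\zeta+\eps^2\ell)\big),\quad\tau\le T.
\]
On $\G$, Lemma~\ref{wakelemma} shows that $Z^\eps$ takes values in $\mathcal A$ and has Lipschitz constant at most $C\ell/\eps$.

Let $s+\eps^2\ell\le\tau\le T$. Let $H$ be a bounded Lipschitz function of $\zeta\wedge s$ and of the path $Z^\eps$ on $[0,s]$. At a time $\eps^2t\in[s+\eps^2\ell,\tau]$, the derivative of $\varphi(Z^\eps)$ is
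\[
1\{m(t-\ell)>\xi\}\;\eps^{-2}\frac d{dt}\varphi(V(t)).
\]
Where the indicator equals one, $\zeta>s$, so $H$ is a Lipschitz function of the path $U^\eps$ on $[0,s]$. Averaging over $\xi$ replaces the indicator by a Lipschitz function of $m(t-\ell)$ that vanishes below $8\delta$. Proposition~\ref{key} applies, and integration in time gives
\begin{multline}\label{mart}
\E\big[1_\G H\,\big(\varphi(Z^\eps(\tau))-\varphi(Z^\eps(s+\eps^2\ell))\big)\big]\\
=\E\Big[1_\G H\int_s^{\tau-\eps^2\ell}1\{s'<\zeta\}\,\LL^\eps\varphi(Z^\eps(s'))\,ds'\Big]+O\big(\eps^{1/3}(\tau-s)\big).
\end{multline}

\medskip\noindent\emph{Tightness.}
The functions $|U-Z^\eps(s)|^2$ and $|U-Z^\eps(s)|^4$ are finite sums of products $H\varphi(U)$, so \eqref{mart} applies to them. The coefficients of $\LL^\eps$ are bounded on $\mathcal A$. Use the Lipschitz bound on $[s,s+\eps^2\ell]$. For $s\le s'\le T$ we find
\[
\E\big[1_\G|Z^\eps(s')-Z^\eps(s)|^2\big]\le C\eps^2\ell^4+C(s'-s).
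\]
For $\tau-s\ge\eps^2\ell$ and $s'\le\tau$, this is at most $C(\tau-s)^{1/2}$. Therefore
\[
\E\big[1_\G|Z^\eps(\tau)-Z^\eps(s)|^4\big]\le C\eps^4\ell^8+C(\tau-s)^{3/2}+C\eps^{1/3}(\tau-s)\le C(\tau-s)^{7/6}.
\]
For $\tau-s<\eps^2\ell$ the last bound follows from the Lipschitz bound alone. Kolmogorov's criterion and Lemma~\ref{good} show that $Z^\eps$ is tight.

\medskip\noindent\emph{Identification of the limit.}
Let $(Z,\bar\zeta)$ be a subsequential limit of $(Z^\eps,\zeta\wedge T)$. The path $Z$ is constant after $\bar\zeta$. By \eqref{mart} and Lemma~\ref{average},
\[
\varphi(Z(\tau))-\int_0^{\tau\wedge\bar\zeta}\LL\varphi(Z(s))\,ds
\]
is a martingale for the filtration generated by $Z(\tau)$ and $\tau\wedge\bar\zeta$.

On $\{|U|\ge u_*+\delta\}$ the coefficients of $\LL$ are smooth, and bounded together with their derivatives. After a smooth cutoff at smaller speeds, the martingale problem is well posed. A solution up to a stopping time can be continued to a solution for all times \cite[Chapter 6]{SV}. So, on a suitable probability space, $Z=U(\cdot\wedge\bar\zeta)$, where $U$ is the limit diffusion. By continuity of the margin, the margin of $Z$ at $\bar\zeta$ is at most $9\delta$ if $\bar\zeta<T$.

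\medskip\noindent\emph{Removal of the auxiliary stopping.}
The random function $u\mapsto\zeta_u(U)\wedge T$ is monotone. For all but countably many $u>u_*$ it is therefore almost surely continuous at $u$. Fix such a $u$, and take $\delta$ so small that $u>u_*+10\delta$.

Let $E_K$ be the event that $|U|<K-10\delta$ up to time $\zeta_u(U)\wedge T$. Its probability tends to one as $K\to\infty$, since the coefficients are bounded. On $E_K$ the margin of $U$ at that time exceeds $9\delta$. Hence $Z=U$ up to a slightly later time, or up to $T$.

Realize the convergence $Z^\eps\to Z$ almost surely. If $\|Z^\eps-Z\|_\infty\le\theta$, then
\[
\zeta_{u+\theta}(Z)\le\zeta_u(Z^\eps)\le\zeta_{u-\theta}(Z).
\]
So $\mathcal S_uZ^\eps\to\mathcal S_uU$ on $E_K$. On the same event, the margin of $Z^\eps$ at $\zeta_u(Z^\eps)\wedge T$ exceeds $9\delta$ for small $\eps$, and then $\mathcal S_uZ^\eps=\mathcal S_uU^\eps$ on $[0,T]$. Letting $K\to\infty$ proves the claim. Taking $T$ through the integers gives the two statements.
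\end{proof}

\begin{proof}[Proof of Theorem~\ref{fast}(2)]
Here $u_*=0$, so the convergence just proved holds for arbitrarily small $u$. The set $\{J_T>u\}$ is open. If a stopped path belongs to it, then no stopping took place on $[0,T]$. By Lemma~\ref{simple}, $\Pr[J_T(U)>u]\to1$ as $u\to0$. Hence the unstopped processes converge on $[0,T]$.
\end{proof}

\appendix

\section{The Gibbs state}

The following lemma is a continuum version of Dobrushin's uniqueness criterion; see \cite{MP} for a larger range of activities. Put $\phi=\eps\beta_\eps\Phi$ and $\alpha_\eps=z\int(1-e^{-\phi})$. In Theorem~\ref{fast}, $\alpha_\eps$ is a constant less than one. In Theorem~\ref{weak}, $\alpha_\eps\to0$. In both cases $\alpha_\eps\le\alpha$ for a fixed $\alpha\in(0,1)$.

\begin{lemma}\label{gibbs}\text{ }
\begin{enumerate}[(1)]
\item Given the configuration outside any set $\Omega$, the positions in $\Omega$ are dominated by a Poisson process of intensity $z$.
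\item Let $\Omega'\subset\Omega$ have distance at least $r\ge1$ from the complement of $\Omega$. The law of the configuration in $\Omega'$, given the one outside $\Omega$, is within $z|\Omega'|\alpha^{r-1}$ of its unconditional law in total variation.
\item As $\eps\to0$, the law of the positions in any bounded set converges in total variation. The limit process is invariant under translations and rotations. In Theorem~\ref{weak} it is Poisson with intensity $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The momenta are independent marks, so we consider only positions. The conditional law in $\Omega$ is the stationary law of a birth and death chain. Points die at rate one. Births are proposed with intensity $z$, and one at $x$ is accepted with probability $\prod_je^{-\phi(x-x_j)}$. Accepting all proposals gives the Poisson process, which proves (1).

Run two chains with different boundary conditions, using the same proposals, acceptance variables and death clocks. In the stationary state of the pair, let $\nu(x)\le z$ be the intensity of points present in only one chain. Such points are created at the same rate as they die. If $x$ is at distance more than one from the complement of $\Omega$, this gives
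\[
\nu(x)\le z\int\big(1-e^{-\phi(x-y)}\big)\,\nu(y)\,dy .
\]
By induction, $\nu\le z\alpha^k$ at distance more than $k$ from the complement. Integrating over $\Omega'$ and averaging over one boundary condition proves (2).

In Theorem~\ref{fast}, $\phi$ does not depend on $\eps$. By (2), the local laws converge to the limit of the Gibbs states in large balls with empty boundary condition, which is rotation invariant. Translation invariance is inherited from the torus. In Theorem~\ref{weak}, the rejected proposals have intensity at most $z\alpha_\eps\to0$. This proves (3).
\end{proof}

By (1) and the Cauchy--Schwarz inequality, statements (2) and (3) extend to expectations of functions bounded by a polynomial in the number of particles. This is how they are used above.

\section{Self-intersections of the limit path}

The analogue of the next lemma for a particle of constant speed is used in \cite{KP}.

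\begin{lemma}\label{simple}
Let $d\ge3$, and let $U$ be the diffusion \eqref{Lfast} started at $e$. Then $J_T(U)>0$ almost surely for every $T<T_*$.
\end{lemma}

\begin{proof}
Write $U=r\Theta$ with $|\Theta|=1$, and $X(\tau)=\int_0^\tau U$. The chord speed is continuous on the compact set $\{0\le s\le s'\le T\}$, and positive on the diagonal by \eqref{speed}. It is therefore enough to show that $X([0,s_1])$ and $X([s_2,T])$ are almost surely disjoint for rational $s_1<s_2$.

The generator of $(\tau,\Theta,X)$ is
\[
\partial_\tau+r\,\Theta\cdot\nabla_X+AM^{-2}r^{-3}\sum_{j<k}L_{jk}^2,
\]
where the $L_{jk}$ generate the rotations of $\Theta$. Single and double brackets of the $L_{jk}$ with the first order part produce the directions $L_{jk}\Theta$ and $\sum L_{jk}^2\Theta=-(d-1)\Theta$ in the variable $X$. These span $\R^d$. By H\"ormander's theorem \cite{Hor}, the pair $(\Theta(s_2),X(s_2))$ has a density, given the path up to time $s_1$.

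Condition also on $\Theta$ on $[s_2,T]$. By the Markov property, $X(s_2)$ still has a density. An intersection forces $X(s_2)$ into the set
\[
\Big\{X(s)-\int_{s_2}^{s'}U:\ s\le s_1,\ s_2\le s'\le T\Big\},
\]
which is fixed by the conditioning. This set is a Lipschitz image of a rectangle, so it has Lebesgue measure zero when $d\ge3$.
\end{proof}

\end{document}
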